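\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cs}{\mathfrak{cs}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title[Limiting nodal sets and energy bounds]{Limiting nodal sets and energy bounds\\ for Taubes's Seiberg--Witten equations}
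\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Enciso, Peralta-Salas and Torres de Lizaur proved that the nodal sets of solutions to Taubes's Seiberg--Witten equations with parameter $r_n\to\infty$ accumulate on an invariant set of the underlying exact volume-preserving field, provided that the energy is $o(r_n^{1/2})$. Our first main result removes the hypothesis on the energy and shows that this invariant set supports the limiting measure. Our second main result concerns monotone one-parameter families of fields of positive helicity: almost every member admits solutions of bounded energy whose limiting nodal set is a nonempty finite union of periodic orbits. As consequences, the almost existence theorem holds in every exact symplectic 4-manifold, and the periodic orbits of a $C^\infty$-generic nonvanishing exact volume-preserving field on a closed 3-manifold have closure of positive volume.
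\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The equations with which Taubes proved the three-dimensional Weinstein conjecture~\cite{T07} make sense well beyond contact geometry~\cite{T09}. Let $M$ be a closed connected 3-manifold, oriented by a volume form~$\mu$. Let $X$ be a smooth nonvanishing vector field which is \emph{exact}, meaning that $i_X\mu=d\ga$ for a 1-form~$\ga$. Its \emph{helicity} is $\cH(X):=\int_M\ga\wedge d\ga$. A metric~$g$ is \emph{adapted} if it has volume form~$\mu$ and $|X|=1$. With $\la:=g(X,\cdot)$, the equations are
\begin{equation}\label{SW}
*F_A=r(\la-\psi^\dagger\si\psi)+\varpi\,,\qquad D_A\psi=0\,.
\end{equation}
Here $A$ is a connection, $\psi$ is a spinor, $r\geq1$ is a parameter and $\varpi$ is a fixed 1-form; see Section~\ref{S.setting}. To a sequence of solutions $(r_n,\psi_n,A_n)$ one attaches the \emph{energies} and the approximate nodal sets
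\[
\cE_n:=\int_M\la\wedge F_{A_n}\,,\qquad Z_n(\ep):=\{p\in M:|\psi_n(p)|^2\leq\ep\}\,.
\]
Their known relation with the dynamics of~$X$ is as follows.

\begin{theorem}[Taubes~\cite{T09}; Enciso, Peralta-Salas and Torres de Lizaur~\cite{EPT}]\label{T.known}
If $\cH(X)>0$, then for a suitable~$\varpi$ there are solutions with $r_n\to\infty$ and $\max_M(1-|\psi_n|^2)$ bounded below by a positive constant. For such a sequence:
\begin{enumerate}
\item If $\cE_n$ is bounded, $X$ has a periodic orbit. If $\cE_n\to\infty$, the measures $\cE_n^{-1}\la\wedge F_{A_n}$ subconverge to an invariant probability measure~$\si_\infty$.
\item If $\cE_n=o(r_n^{1/2})$, the sets $Z_n(\ep)$ subconverge in the Hausdorff metric to a nonempty invariant set independent of $\ep\in(0,1)$. One can also replace~$\ep$ by $C\max(r_n^{-1/4},\cE_nr_n^{-1/2})$.
\end{enumerate}
\end{theorem}

Item~(2) is the main result of~\cite{EPT} (Theorem~1.5 there). It leaves two questions open. The energy can a priori be of order~$r_n$, so one would like to know what happens beyond the threshold~$r_n^{1/2}$. Moreover, the limiting set is identified only when the energy is bounded, so one would like to produce solutions of bounded energy for fields that are not Reeb fields. We address both questions.

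\subsection{Invariance of the limiting nodal set for arbitrary energy growth}

Our first theorem makes no assumption on the energy or on the helicity.

\begin{theorem}\label{T.1}
There is a constant $C_0$, depending only on the data in~\eqref{SW}, with the following property. Let $(r_n,\psi_n,A_n)$ be any sequence of solutions with $r_n\to\infty$ and $\min_M|\psi_n|^2\leq1-C_0/r_n$. Then:
\begin{enumerate}
\item For large~$n$, all the sets $Z_n(\ep)$ with $C_0/r_n\leq\ep\leq1-C_0/r_n$ are nonempty, and any two of them are at Hausdorff distance at most $C_0r_n^{-1/2}\log r_n$. Hence they have a common limit~$Z_\infty$ along any subsequence for which $Z_n(\frac12)$ converges.
\item $Z_\infty$ is invariant under the flow of~$X$.
\item Along that subsequence, $|F_{A_n}|\leq C_0$ on any given compact subset of $M\setminus Z_\infty$ once $n$ is large. In particular, if $\cE_n\to\infty$, every limiting measure~$\si_\infty$ is supported in~$Z_\infty$.
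\end{enumerate}
\end{theorem}

The argument in~\cite{EPT} uses the energy bound to find a local minimum of the spinor on a small transverse disk. We use instead a differential inequality for the reciprocal of its main component, to which a barrier applies on any small ball.

\subsection{Bounded energy for almost every field in a monotone family}

Let $\ga_t$ be a smooth family of 1-forms, with $t$ in an open interval~$I$, and define $X_t$ by $i_{X_t}\mu=d\ga_t$. We call the family \emph{monotone} if
\[
\dot\ga_t(X_t)>0\quad\text{on $M$, for all $t\in I$}\,.
\]
Every nonvanishing exact field lies in such a family: for small~$t$, take $\ga_t:=\ga+t\la$, so that $X_t=X+t\operatorname{curl}X$. Given a metric~$g$ with volume form~$\mu$, the metric $g_t:=|X_t|\,g$ is adapted to the reparametrized field $\widetilde X_t:=|X_t|^{-3/2}X_t$ and the volume form $|X_t|^{3/2}\mu$.

\begin{theorem}\label{T.2}
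Consider a monotone family with $\cH(X_t)>0$. For almost every $t\in I$:
\begin{enumerate}
\item The equations~\eqref{SW} for $(\widetilde X_t,g_t)$, with $\varpi=0$, have a sequence of solutions with $r_n\to\infty$ and bounded energy whose limiting nodal set~$Z_\infty$ is a nonempty finite union of periodic orbits of~$X_t$.
\item With $O$ ranging over the periodic orbits of~$X_t$,
\[
\sup_O\frac{\int_O\ga_t}{\int_O\dot\ga_t}\geq\frac{\int_M\ga_t\wedge d\ga_t}{\int_M\dot\ga_t\wedge d\ga_t}\,.
\]
\end{enumerate}
\end{theorem}

This has two consequences in which the Seiberg--Witten equations do not appear.

\begin{corollary}\label{C.almost}
In any monotone family, whatever the helicity, almost every~$X_t$ has a periodic orbit. In particular, let $h$ be a smooth function on a symplectic 4-manifold $(W,\Omega)$, and suppose that $\Omega$ restricts to an exact form on a compact regular component of $h^{-1}(0)$. Then $h^{-1}(t)$ carries a periodic orbit of the Hamiltonian flow for almost every~$t$ near~$0$.
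\end{corollary}

\begin{corollary}\label{C.generic}
For $X$ in a $C^\infty$-residual subset of the nonvanishing exact fields on $(M,\mu)$, the closure~$P$ of the union of the periodic orbits has positive volume. If moreover $\cH(X)>0$, then every primitive~$\ga$ of $i_X\mu$ satisfies
\[
\int_P\max\{\ga(X),0\}\,\mu\geq\cH(X)\,.
\]
\end{corollary}

Exactness is automatic for volume-preserving fields on~$S^3$, or on any rational homology sphere. In Corollary~\ref{C.almost} it cannot be dropped, because of Zehnder's torus, and the word ``almost'' cannot be dropped, because of the horocycle flow; see~\cite{Gi}.

The almost existence theorem in $\mathbb R^{2n}$ is due to Hofer, Zehnder and Struwe~\cite{HZ,St}. The extensions we know of require something of the ambient manifold, such as a finite capacity or a Floer-theoretic condition~\cite{Gi,BDHO}, or a supply of holomorphic curves~\cite{FH}. In dimension four the closest work is that of Prasad~\cite{Pr}. He finds two orbits on almost every level, and generically infinitely many, in~$\mathbb R^4$ and in certain manifolds that embed in a closed symplectic manifold with $b^+=1$. Intrinsic results are available for Reeb fields~\cite{T07,Ir}, for stable Hamiltonian structures~\cite{HT} and, by recent work of Cardona, Edtmair and Prasad~\cite{CEP}, for suitable perturbations of the latter. The corollaries above need neither an ambient hypothesis nor stability. On the other hand, we do not obtain density of periodic orbits as in~\cite{Ir,CEP}, and we do not decide whether a prescribed field of positive helicity has a periodic orbit.

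The proof of Theorem~\ref{T.2} rests on a normalized min-max value $c(t,r)$ of the kind introduced by Taubes. Its $t$-derivative is comparable to the energy. Its $r$-derivative is a Chern--Simons term, which Taubes bounds by the energy in~\cite[(4.3) and~(4.5)]{T09}. The new observation is that these two facts combine into a transport inequality
\[
|\partial_rc|\leq Br^{-1-\de}(\partial_tc+B)\,,
\]
whose speed is integrable at $r=\infty$. This bounds~$c$ uniformly in~$r$, and one concludes in the spirit of Struwe's monotonicity argument~\cite{St}. Along the way we obtain the Weyl law~\eqref{weyl}, whose contact version is due to Cristofaro-Gardiner, Hutchings and Ramos~\cite{CGHR}; see also Sun~\cite{Sun}. Item~(2) is an analogue of Hutchings's mean action inequality~\cite{Hu}.

\subsection{Structure of the paper}

Section~\ref{S.setting} collects the estimates of Taubes that we need. Theorem~\ref{T.1} is proved in Section~\ref{S.nodal}. The min-max values are constructed in Section~\ref{S.minmax} and used in Section~\ref{S.energy} to prove Theorem~\ref{T.2}. The corollaries are derived in Section~\ref{S.dyn}.

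\section{Setting and preliminary estimates}\label{S.setting}

\subsection{Definitions}

Fix a spin-c structure with torsion first Chern class, for instance one induced by a spin structure. Its Clifford multiplication~$\si$ satisfies $\si(e_1)\si(e_2)\si(e_3)=1$ on oriented orthonormal frames. Fix a spin-c connection~$\nabla_0$ that is flat on the determinant bundle. Any spin-c connection is then $\nabla_A=\nabla_0-iA$ for a real 1-form~$A$, and we write $D_A$ for its Dirac operator. We set
\[
F_A:=dA\,,\qquad \cs(A):=\int_MA\wedge dA\,,\qquad \psi^\dagger\si\psi(V):=-i\psi^\dagger\si(V)\psi\,.
\]
The 1-form $\varpi$ is smooth and coexact.

\begin{remark}
Our $A$ is the 1-form called $a_r$ in~\cite[Appendix~A]{EPT}. The curvature used in that paper differs from ours by a fixed 2-form, which is absorbed into~$\varpi$. The equations are therefore the same, and the energies differ by a constant.
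\end{remark}

We split $\psi=(\al,\be)$ along the $\pm i$ eigenbundles of $\si(X)$, and denote by~$\nabla$ the projected connections on these bundles. The off-diagonal part of~$\nabla_A$ is a tensor independent of~$A$. We put
\[
w:=1-|\al|^2\,,\qquad \Theta:=r|w|\,.
\]
Constants $C$, $c$ and those implicit in $O(\cdot)$ do not depend on~$r$ or on the solution. They are uniform when $(X,g)$ ranges over a compact smooth family.

\subsection{A priori estimates}

\begin{lemma}[{\cite[Lemma~3.1]{T09}}]\label{L.apriori}
Every solution to~\eqref{SW} with $r\geq1$ satisfies
\[
w\geq-\frac Cr\,,\qquad|\be|^2\leq\frac{C|w|}r+\frac C{r^2}\,,\qquad|\nabla\al|\leq C\sqrt r\,,\qquad|\nabla\be|\leq C\,.
\]
\end{lemma}

The component of $\psi^\dagger\si\psi$ along~$\la$ is $|\al|^2-|\be|^2$, and the orthogonal component has norm $2|\al||\be|$. Since $rw=\Theta+O(1)$, the lemma gives
\begin{equation}\label{curv}
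|{*F_A}-\Theta\la|\leq C(1+\sqrt\Theta)\,,\qquad|F_A|\leq Cr\,,\qquad|\nabla F_A|\leq Cr^{3/2}\,.
\end{equation}
In a local orthonormal frame $\{X,e_1,e_2\}$, the two components of $D_A\psi=0$ give
\begin{equation}\label{dirac}
\nabla_X\al=O(1)\,,\qquad\nabla_{e_2}\al=\pm i\nabla_{e_1}\al+O(1)\,.
\end{equation}
The first component of the Weitzenb\"ock formula for $D_A^2\psi=0$ is
\begin{equation}\label{weitz}
\nabla^*\nabla\al=r(1-|\psi|^2)\al+O(|\psi|+|\nabla\be|)=rw\al+O(1)\,.
\end{equation}

The next lemma is a variant of~\cite[Lemma~4.3]{T09}.

\begin{lemma}\label{L.cs}
Let $\zeta$ be a 1-form with $\zeta(X)>0$. With $C$ depending also on~$\zeta$, every solution satisfies
\[
\|F_A\|_{L^1}+\|\Theta\|_{L^1}\leq C\Big(\int_M\zeta\wedge F_A+C\Big)\,,\qquad|\cs(A)|\leq Cr^{2/3}\|F_A\|_{L^1}^{4/3}\,.
\]
\end{lemma}

\begin{proof}
By~\eqref{curv}, we have $\langle\zeta,*F_A\rangle\geq c\Theta-C$ and $|F_A|\leq2\Theta+C$ pointwise, which gives the first bound. As $\cs(A)$ depends only on~$dA$, for the second we may take $A$ coexact. It is then obtained from~$F_A$ through a kernel of size $O(\dist^{-2})$, so $|A|\leq C(\rho r+\rho^{-2}\|F_A\|_{L^1})$ for every $\rho>0$. Optimize in~$\rho$ and use $|\cs(A)|\leq\|A\|_{L^\infty}\|F_A\|_{L^1}$.
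\end{proof}

We also need Taubes's estimate for the spectral flow, in which crossings from negative to positive count positively.

\begin{lemma}[{\cite[Theorem~2 and Proposition~2.2]{Tsf}}]\label{L.sf}
There are $\de\in(0,\frac18]$ and $C$ such that the following holds whenever $\Lambda\geq1$, $|dA|\leq\Lambda$ and $|\nabla dA|\leq\Lambda^{3/2}$. The complex spectral flow from $D_0$ to~$D_A$ differs from $\cs(A)/8\pi^2$ by at most $C\Lambda^{2-4\de}$, and $D_A$ has at most $C(L+\sqrt\Lambda)^3$ eigenvalues in $[-L,L]$ for every $L>0$.
\end{lemma}

The second assertion makes the convention for zero eigenvalues irrelevant.

\section{A maximum principle without energy bounds: proof of Theorem~\ref{T.1}}\label{S.nodal}

\subsection{Step 1: the maximum principle}

\begin{proposition}\label{P.max}
There are constants $K\geq2$ and $c,\rho_0>0$ with the following property. If a solution satisfies $|\al|^2\geq\ep\geq K/r$ on a closed ball of center~$p$ and radius $\rho\leq\rho_0$, then
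\[
w(p)\leq\frac Kr+\frac3\ep\,e^{-c\sqrt r\rho}\,.
\]
\end{proposition}

\begin{proof}
Let $u:=|\al|^2$. By~\eqref{weitz},
\[
\Delta u=2|\nabla\al|^2-2ru(1-u)+O(1)\,.
\]
As in~\cite[Proposition~2.5]{EPT}, the Dirac equation controls $\nabla\al$ by~$\nabla u$. Indeed, $e_j\cdot\nabla u=2\Real(\bar\al\nabla_{e_j}\al)$, so~\eqref{dirac} yields
\[
|\nabla u|\geq2\sqrt u\,(|\nabla_{e_1}\al|-C)\,,\qquad|\nabla\al|\leq\sqrt2\,|\nabla_{e_1}\al|+C\,.
\]
Hence $|\nabla\al|^2\leq|\nabla u|^2/u+C$ on the ball. For $y:=u^{-1}-1$ the gradient terms cancel:
\[
\Delta y=-\frac{\Delta u}{u^2}+\frac{2|\nabla u|^2}{u^3}\geq2ry-C(1+y)^2\,.
\]
If $K/r\leq y\leq r/K$, then $(1+y)^2\leq4ry/K$. Taking $K$ large, we get
\begin{equation}\label{suby}
\Delta y\geq ry\qquad\text{wherever }K/r\leq y\leq r/K\,.
\end{equation}

Let $\rho_0$ be half the injectivity radius, and set
\[
v:=\big(1+r\dist(p,\cdot)^2\big)^{1/2}\,,\qquad b:=\ep^{-1}e^{c(v-\sqrt r\rho)}\,.
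\]
Since $|\nabla v|^2\leq r$ and $\Delta v\leq Cr$, we have $\Delta b\leq rb$ for a small enough $c\in(0,1)$. On the boundary of the ball, $b\geq\ep^{-1}>y$. Suppose that $y-b-K/r$ had a positive maximum. It would be attained at an interior point, where $K/r<y<\ep^{-1}\leq r/K$. There~\eqref{suby} gives $\Delta(y-b)\geq r(y-b)>0$, which is impossible. Thus $y(p)\leq K/r+b(p)$. Finally, $y-w=w^2/u\geq0$.
\end{proof}

\subsection{Step 2: convergence and invariance}

Apply the proposition with $\ep:=K/r$ and radius $\rho_r:=2c^{-1}r^{-1/2}\log r$. For large~$r$ it shows that
\begin{equation}\label{dich}
w(p)>\frac{2K}r\quad\Longrightarrow\quad|\al(q)|^2<\frac Kr\ \text{ for some $q$ with }\dist(p,q)\leq\rho_r\,.
\end{equation}
Recall that $0\leq|\psi|^2-|\al|^2\leq C/r$. If $C_0$ is large, it follows that each point of the nonempty set $Z_n(1-C_0/r_n)$ is within $\rho_{r_n}$ of a point of $Z_n(C_0/r_n)$. The sets $Z_n(\ep)$ increase with~$\ep$, so item~(1) follows.

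By~\eqref{dirac} and Lemma~\ref{L.apriori}, $|X\cdot\nabla|\psi_n|^2|\leq C$. Hence there is $s_0>0$, independent of~$n$, such that the flow~$\phi^s$ of~$X$ satisfies
\[
\phi^s\big(Z_n(\tfrac14)\big)\subset Z_n(\tfrac12)\qquad\text{for }|s|\leq s_0\,.
\]
Both $Z_n(\frac14)$ and $Z_n(\frac12)$ converge to~$Z_\infty$. Therefore $\phi^s(Z_\infty)\subset Z_\infty$ for $|s|\leq s_0$, and item~(2) follows by iteration.

A compact subset of $M\setminus Z_\infty$ is at distance greater than $\rho_{r_n}$ from $Z_n(\frac12)$ for large~$n$. On it, \eqref{dich} gives $w\leq2K/r_n$, so $\Theta\leq C$ and $|F_{A_n}|\leq C$ by~\eqref{curv}. Enlarging~$C_0$, we obtain item~(3), and Theorem~\ref{T.1} is proved.\qed

\subsection{The case of bounded energy}

We shall use the following form of Taubes's convergence theorem~\cite{T07,T09}. The counting argument in its proof is that of~\cite[Section~4.3]{EPT}.

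\begin{proposition}\label{P.bounded}
Consider solutions with $r_n\to\infty$ and bounded energy. After passing to a subsequence, there are finitely many periodic orbits~$O_i$ and weights $m_i\geq0$ such that, for every 1-form~$\zeta$,
\[
\Big|\lim_{n\to\infty}\int_M\zeta\wedge F_{A_n}-\sum_im_i\int_{O_i}\zeta\Big|\leq C\|\zeta\|_{L^\infty}\,.
\]
The constant $C$ does not depend on the sequence or on its energy. If the collection of orbits is nonempty, then Theorem~\ref{T.1} applies and $Z_\infty=\bigcup_iO_i$.
\end{proposition}

\begin{proof}
If $\min|\psi_n|^2>1-C_0/r_n$ along a subsequence, then $|F_{A_n}|\leq C$ by~\eqref{curv}, and we take the empty collection. Otherwise we may assume that $Z_\infty$ exists and, by Lemma~\ref{L.cs}, that $\Theta_n\mu$ converges to a finite measure~$\nu$.

Given $p\in Z_\infty$, take $p_n\in Z_n(\frac14)$ tending to~$p$. Flow a disk of radius $s_1r_n^{-1/2}$, centered at~$p_n$ and orthogonal to~$X$ there, for time~$s_1$. If $s_1$ is a small constant, Lemma~\ref{L.apriori} and~\eqref{dirac} show that $\Theta_n\geq r_n/2$ on the resulting tube, whose volume is at least $c/r_n$. Hence the arc $\phi^{[0,s_1]}(p)$ has $\nu$-measure at least~$c/2$. The invariant set~$Z_\infty$ thus contains only boundedly many pairwise disjoint arcs of this kind, so it is a finite union of periodic orbits~$O_i$.

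By~\eqref{curv}, $*F_{A_n}-\Theta_n\la$ is bounded in~$L^2$. Along a subsequence we therefore have $*F_{A_n}\to\la\,\nu|_{Z_\infty}+G$ as measures, where $G$ does not charge~$Z_\infty$. By item~(3) of Theorem~\ref{T.1}, $G$ is a 1-form with $|G|\leq C_0$. Let $\chi_\rho$ be a cutoff function equal to~$1$ near~$Z_\infty$, supported in its $\rho$-neighborhood, with $|d\chi_\rho|\leq C/\rho$. Since $F_{A_n}$ is closed, every smooth function~$f$ satisfies
\[
0=\int_{Z_\infty}X\cdot\nabla f\,d\nu+\int_M\langle G,d(\chi_\rho f)\rangle\,\mu\,.
\]
The last integral tends to~$0$ with~$\rho$, because the neighborhood has volume of order~$\rho^2$. So $\nu|_{Z_\infty}$ is invariant, that is, a constant multiple~$m_i$ of arclength on each~$O_i$.
\end{proof}

\section{Min-max values and their derivatives}\label{S.minmax}

In this section and the next we fix a monotone family with $\cH_t:=\cH(X_t)>0$, a metric~$g$ with volume form~$\mu$, and a compact interval $I_0\subset I$. Constants are uniform in $t\in I_0$.

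For a smooth 1-form~$\eta$, consider the gauge-invariant functional
\[
\cL_\eta(A,\Psi):=\frac12\cs(A)-\int_M\eta\wedge dA+\frac12\int_M\langle\Psi,D_A\Psi\rangle\,\mu\,,
\]
defined with the metric~$g$. Its critical points are the solutions of
\begin{equation}\label{crit}
dA=d\eta-\tfrac12*\Psi^\dagger\si\Psi\,,\qquad D_A\Psi=0\,.
\end{equation}
Those with $\Psi=0$ are called \emph{reducible}, and have critical value $-\frac12\int_M\eta\wedge d\eta$.

The system~\eqref{crit} is conformally invariant. Indeed, replace $(g,\si,\Psi)$ by $(e^{2v}g,e^v\si,e^{-v}\Psi)$. Harmonic spinors remain harmonic, the 1-form $\Psi^\dagger\si\Psi$ is multiplied by~$e^{-v}$, and the Hodge star on 1-forms is multiplied by~$e^v$. So if $(A,\Psi)$ is a critical point of $\cL_{r\ga_t}$, then $A$ and
\[
\psi:=(2r|X_t|)^{-1/2}\Psi
\]
solve~\eqref{SW} for $(\widetilde X_t,g_t)$ with $\varpi=0$. All the preceding estimates therefore apply to these critical points. In particular, $|\Psi|\leq C\sqrt r$.

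\subsection{Input from monopole Floer homology}

We use the following facts from Kronheimer and Mrowka~\cite{KM}. For their use in the presence of the exact perturbation~$\eta$, see also~\cite[Section~3]{T07} and~\cite[Section~4]{T09}.

\smallskip\noindent(F1) \emph{Complexes} \cite[Sections~11, 12, 15, 22]{KM}. There is a Banach space~$\cP$ of gauge-invariant functions~$f$, whose norm can be chosen so that $|f|\leq\|f\|$ and $\|\nabla f\|_{L^2}\leq\|f\|(1+\|\Psi\|_{L^2})$. For each~$\eta$ there are arbitrarily small $f\in\cP$ for which the Floer complexes $\widehat C$ and~$\overline C$ of $\cL_\eta+f$ are defined. They are finitely generated in each degree. Each generator lies over a critical point, which is reducible in the case of~$\overline C$. The differentials and the natural map $p:\widehat C\to\overline C$ count possibly broken downward gradient trajectories. If $f_j\to0$, critical points of $\cL_\eta+f_j$ subconverge smoothly, modulo gauge, to a critical point of~$\cL_\eta$, and the Hessians of~$f_j$ at these points tend to zero as operators on~$L^2$.

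\smallskip\noindent(F2) \emph{Invariance} \cite[Sections~23--26]{KM}. The homologies for $(\eta,f)$ and $(\eta',f')$ are canonically isomorphic, through a degree-preserving chain map that counts possibly broken trajectories of $\dot x=-\nabla(\cL_{\eta_s}+f_s)(x)$. Here $\eta_s=\eta+\chi(s)(\eta'-\eta)$, with $\chi$ a fixed cutoff rising from $0$ to~$1$ on $[0,1]$. The path~$f_s$ from $f$ to~$f'$ is constant for $s\leq0$ and for $s\geq1$, and can be taken $C^1$-small if $f$ and~$f'$ are small.

\smallskip\noindent(F3) \emph{Nonvanishing} \cite[Sections~22 and~35.1]{KM}. There is an infinite set $\cK\subset\mathbb N$ such that, for $k\in\cK$, the homology $\widehat{HM}_{-k}$ of~$\widehat C$ is nonzero and $p_*$ is injective on it. (Injectivity comes from the long exact sequence, whose third group vanishes in very negative degrees.)

\smallskip\noindent(F4) \emph{Degree} \cite[Sections~12.3, 14.4, 22.3]{KM}. Let $S(a,v):=(*da-dv,-d^*a)$ act on pairs of a 1-form and a function. The extended Hessian at a critical point is the sum of $S\oplus D_A$, the Hessian of~$f$, and a symmetric bundle map of norm at most $C|\Psi|$. Let $\mathrm{sf}$ be the real spectral flow from $S\oplus D_0$ to this operator. A generator of~$\widehat C$ has degree $-\mathrm{sf}+O(1)$ if it is irreducible, and degree at most $-\mathrm{sf}+O(1)$ if it is reducible. (The reducible generators of~$\widehat C$ correspond to negative Dirac eigenvalues, and their degree decreases with the eigenvalue.)

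\subsection{Construction of the min-max values}

From now on $\ka:=4\pi^2k$, and constants are independent of~$k$.

\begin{proposition}\label{P.minmax}
For each $k\in\cK$ there is a function~$\ell_k$ on the space of smooth 1-forms, locally Lipschitz in the $C^1$ norm, such that:
\begin{enumerate}
\item $\ell_k(\eta)\geq-\frac12\int_M\eta\wedge d\eta$.
\item For all $t\in I_0$ and $r\geq1$, there is a critical point $(A,\Psi)$ of $\cL_{r\ga_t}$ with critical value $\ell_k(r\ga_t)$ and
\begin{equation}\label{csbound}
\min\{r^2\cH_t,\ka\}-Cr^{2-4\de}\leq\cs(A)\leq\ka+Cr^{2-4\de}\,.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a nonzero class in $\widehat{HM}_{-k}$. Let $\ell_k(\eta,f)$ be the minimum, over the cycles representing it, of the largest value of $\cL_\eta+f$ on a generator appearing in the cycle.

The Weitzenb\"ock formula gives
\[
\|\nabla\cL_0\|_{L^2}^2=\|dA\|_{L^2}^2+\|\nabla_A\Psi\|_{L^2}^2+\frac14\int_M\big(|\Psi|^4+\mathrm{scal}\,|\Psi|^2\big)\mu\,,
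\]
so $\|dA\|_{L^2}+\|\Psi\|_{L^2}\leq C(1+\|\nabla\cL_0\|_{L^2})$. Along a trajectory as in~(F2) with $f_s$ small, it follows that $\|dA\|_{L^2}\leq C(1+\|d\eta_s\|_{L^2}+\|\dot x\|_{L^2})$. Thus, for $s\in[0,1]$,
\begin{align*}
\frac d{ds}(\cL_{\eta_s}+f_s)(x(s))&=-\|\dot x\|_{L^2}^2-\int_M\dot\eta_s\wedge dA+\dot f_s(x)\\
&\leq C\|\eta-\eta'\|_{L^2}\big(1+\|\eta\|_{C^1}+\|\eta'\|_{C^1}\big)+\|\dot f_s\|\,.
\end{align*}
On the rest of a broken trajectory the functional does not increase. Therefore
\[
\ell_k(\eta',f')\leq\ell_k(\eta,f)+C\|\eta-\eta'\|_{L^2}\big(1+\|\eta\|_{C^1}+\|\eta'\|_{C^1}\big)+o(1)
\]
as $f,f'\to0$. By symmetry, $\ell_k(\eta):=\lim_{f\to0}\ell_k(\eta,f)$ exists and is locally Lipschitz.

By~(F3), any cycle representing our class has nonzero image under~$p$. Hence $\ell_k(\eta,f)$ is at least some reducible critical value of $\cL_\eta+f$. Letting $f\to0$ proves item~(1).

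For item~(2), take $f_j\to0$ and generators of degree~$-k$ realizing $\ell_k(r\ga_t,f_j)$. We may assume that the underlying critical points converge to a critical point $(A,\Psi)$ of $\cL_{r\ga_t}$, and that they are all irreducible or all reducible. For large~$j$, their extended Hessians differ from $S\oplus D_A$ by operators of norm at most $C\sqrt r$. Such a perturbation changes the spectral flow by at most the number of eigenvalues of $S\oplus D_A$ in $[-C\sqrt r,C\sqrt r]$. This number is $O(r^{3/2})$, by~\eqref{curv}, Lemma~\ref{L.sf} and the Weyl bound for~$S$. The real spectral flow of the Dirac operator is twice the complex one, so Lemma~\ref{L.sf} gives
\[
\mathrm{sf}=\frac{\cs(A)}{4\pi^2}+O(r^{2-4\de})\,.
\]
In the irreducible case, (F4) yields $\cs(A)=\ka+O(r^{2-4\de})$. In the reducible case it yields $\cs(A)\leq\ka+Cr^{2-4\de}$, while $\Psi=0$ forces $\cs(A)=r^2\cH_t$. Either way \eqref{csbound} holds.
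\end{proof}

\subsection{Differentiating a critical value}

The critical points just obtained may be degenerate, and need not vary continuously with the parameters. The following lemma makes this harmless.

\begin{lemma}\label{L.der}
Let $\eta_\tau$ be a smooth path of 1-forms and $\ell(\tau)$ a locally Lipschitz function. For almost every~$\tau$, every critical point $(A,\Psi)$ of $\cL_{\eta_\tau}$ with critical value $\ell(\tau)$ satisfies
\[
\ell'(\tau)=-\int_M\dot\eta_\tau\wedge dA\,.
\]
\end{lemma}

\begin{proof}
Let $\mathcal X$ be the separable Hilbert space of pairs $(A,\Psi)$ of class~$H^{1/2}$ with $d^*A=0$. Every solution of~\eqref{crit} is gauge equivalent to a smooth element of~$\mathcal X$. As $H^{1/2}\subset L^3$, the functional $\cL_\eta$ is a continuous cubic polynomial on~$\mathcal X$. Its Hessian at a smooth point is a compact perturbation of $*d\oplus D_0$, so it is a Fredholm map $\mathcal X\to\mathcal X^*$ of index zero. For an analytic functional with such a Hessian at a critical point~$x$, the \L ojasiewicz--Simon inequality~\cite[Theorem~1]{FM} provides $\theta\in[\frac12,1)$ and $C_x$ with
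\begin{equation}\label{LS}
|\cL_\eta(x')-\cL_\eta(x)|^\theta\leq C_x\|d\cL_\eta(x')\|_{\mathcal X^*}\qquad\text{for $x'$ near $x$}\,.
\end{equation}

Let $\Sigma$ be the set of pairs $(\tau,x)\in\mathbb R\times\mathcal X$ such that $x$ is a smooth critical point of $\cL_{\eta_\tau}$ with value $\ell(\tau)$. Fix a countable base of $\mathbb R\times\mathcal X$. Discard the countably many~$\tau$ for which the intersection of~$\Sigma$ with some basic open set projects exactly onto~$\{\tau\}$. Discard also the null set where $\ell$ is not differentiable.

For any remaining~$\tau$, each $(\tau,x)\in\Sigma$ is a limit of points $(\tau_j,x_j)\in\Sigma$ with $\tau_j\neq\tau$. Write $x_j=(A_j,\Psi_j)$. Since $x_j$ is critical for $\cL_{\eta_{\tau_j}}$, we have $\|d\cL_{\eta_\tau}(x_j)\|_{\mathcal X^*}=O(|\tau_j-\tau|)$. By~\eqref{LS}, $\cL_{\eta_\tau}(x_j)-\ell(\tau)=o(|\tau_j-\tau|)$. Hence
\[
\ell(\tau_j)-\ell(\tau)=-\int_M(\eta_{\tau_j}-\eta_\tau)\wedge dA_j+o(|\tau_j-\tau|)\,.
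\]
Divide by $\tau_j-\tau$ and let $j\to\infty$.
\end{proof}

\section{Energy bounds along monotone families: proof of Theorem~\ref{T.2}}\label{S.energy}

It suffices to prove the theorem for almost every~$t$ in an arbitrary compact interval~$J$ contained in the interior of~$I_0$. For each $k\in\cK$, $t\in I_0$ and $r\geq1$, choose a critical point $(A,\Psi)$ as in Proposition~\ref{P.minmax}, and set
\[
c_k(t,r):=-\frac{\ell_k(r\ga_t)}r\,,\qquad T_k(t,r):=\int_M\dot\ga_t\wedge dA\,,\qquad\cs_k(t,r):=\cs(A)\,.
\]
Since $D_A\Psi=0$,
\begin{equation}\label{action}
c_k(t,r)=\int_M\ga_t\wedge dA-\frac{\cs_k(t,r)}{2r}\,.
\end{equation}
The function $c_k$ is locally Lipschitz. Along any smooth curve $\tau\mapsto(t,r)$, Lemma~\ref{L.der} and~\eqref{action} give
\begin{equation}\label{der}
\frac{dc_k}{d\tau}=T_k\,\frac{dt}{d\tau}+\frac{\cs_k}{2r^2}\,\frac{dr}{d\tau}\qquad\text{for almost every }\tau\,.
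\end{equation}
We take $k$ large and define $R=R_k$ by
\[
R^{2-4\de}=\ka\,.
\]

\subsection{Step 1: the range $r\leq R$}

This step adapts the computation of~\cite{CGHR,Sun}. Fix $t\in I_0$ and let $r_*:=(\ka/\cH_t)^{1/2}$, which lies in $[1,R]$ for large~$k$. Item~(1) of Proposition~\ref{P.minmax} says that $c_k(t,r_*)\leq r_*\cH_t/2$. Integrating~\eqref{der} from $r_*$ to~$R$ and using~\eqref{csbound},
\[
c_k(t,R)\leq\frac{r_*\cH_t}2+\frac\ka{2r_*}+CR^{1-4\de}\,.
\]
On the other hand, $|c_k(t,1)|\leq C$ by~\eqref{action}, \eqref{curv} and Lemma~\ref{L.cs}. Integrating from $1$ to~$R$,
\[
c_k(t,R)\geq\frac{(r_*-1)\cH_t}2+\frac\ka2\Big(\frac1{r_*}-\frac1R\Big)-CR^{1-4\de}\,.
\]
Since $r_*\cH_t=\ka/r_*=\sqrt{\ka\cH_t}$ and $\ka/R=R^{1-4\de}$, we conclude that
\begin{equation}\label{initial}
\big|c_k(t,R)-\sqrt{\ka\cH_t}\big|\leq CR^{1-4\de}=C\sqrt\ka\,R^{-2\de}\qquad\text{for all }t\in I_0\,.
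\end{equation}

\subsection{Step 2: the transport inequality}

For $r\geq R$, \eqref{csbound} gives $|\cs_k|\leq Cr^{2-4\de}$. Interpolating with the second bound in Lemma~\ref{L.cs},
\[
|\cs_k|=|\cs_k|^{3/4}|\cs_k|^{1/4}\leq Cr^{1/2}\|F_A\|_{L^1}\,r^{1/2-\de}\,.
\]
Because the family is monotone, the first bound in that lemma applies with $\zeta=\dot\ga_t$. So there is a constant~$B$, independent of $k$, $t$ and $r\geq R$, such that
\begin{equation}\label{transport}
\|F_A\|_{L^1}\leq B(T_k+B)\,,\qquad\frac{|\cs_k|}{2r^2}\leq Br^{-1-\de}(T_k+B)\,.
\end{equation}

Given $t\in J$ and $r\geq R$, consider the curves
\[
t_\pm(s):=t\pm\frac B\de\big(s^{-\de}-r^{-\de}\big)\,,\qquad R\leq s\leq r\,.
\]
They end at $t_\pm(r)=t$. They also satisfy $|t_\pm(s)-t|\leq CR^{-\de}$, however large $r$~is, so they stay in~$I_0$ for large~$k$. Along them the energy term cancels: by~\eqref{der} and~\eqref{transport},
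\[
\pm\frac d{ds}c_k(t_\pm(s),s)=-Bs^{-1-\de}T_k\pm\frac{\cs_k}{2s^2}\leq B^2s^{-1-\de}
\]
for almost every~$s$. Integrating,
\[
c_k(t_-(R),R)-C\leq c_k(t,r)\leq c_k(t_+(R),R)+C\,.
\]
We now use~\eqref{initial}, the smoothness of $t\mapsto\sqrt{\cH_t}$ and the inequality $R\geq\sqrt\ka$. The result is
\begin{equation}\label{weyl}
\big|c_k(t,r)-\sqrt{\ka\cH_t}\big|\leq C\ka^{(1-\de)/2}\qquad\text{for all }t\in J\text{ and }r\geq R_k\,.
\end{equation}

\subsection{Step 3: bounded energy for almost every parameter}

By~\eqref{der}, for each fixed~$r$ the function $T_k(\cdot,r)$ agrees almost everywhere with $\partial_tc_k(\cdot,r)$, so it is measurable. By~\eqref{transport}, it is bounded below by~$-B$ when $r\geq R_k$. Define
\[
T_k(t):=\liminf_{n\to\infty,\ n\in\mathbb N}T_k(t,n)\,,\qquad T(t):=\liminf_{k\to\infty,\ k\in\cK}\frac{T_k(t)}{\sqrt\ka}\geq0\,.
\]
For any $[a,b]\subset J$, Fatou's lemma and~\eqref{weyl} give
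\[
\int_a^bT_k(t)\,dt\leq\liminf_{n\to\infty}\big[c_k(b,n)-c_k(a,n)\big]\leq\sqrt{\ka\cH_b}-\sqrt{\ka\cH_a}+C\ka^{(1-\de)/2}\,.
\]
A second application of Fatou's lemma gives $\int_a^bT\leq\sqrt{\cH_b}-\sqrt{\cH_a}$. By the Lebesgue differentiation theorem, almost every $t\in J$ therefore satisfies
\begin{equation}\label{good}
T_k(t)<\infty\ \text{ for all large }k\in\cK\,,\qquad T(t)\leq\frac d{dt}\sqrt{\cH_t}=\frac{\int_M\dot\ga_t\wedge d\ga_t}{\sqrt{\cH_t}}\,.
\end{equation}

\subsection{Step 4: the periodic orbits}

Fix $t$ satisfying~\eqref{good} and a large $k\in\cK$. Choose integers $r_n\to\infty$ with $T_k(t,r_n)\to T_k(t)$. By~\eqref{transport}, the curvatures of the corresponding solutions are bounded in~$L^1$, so their energies are bounded. Moreover, $\cs_k(t,r_n)/r_n\to0$ by Lemma~\ref{L.cs}.

Apply Proposition~\ref{P.bounded} with $\zeta=\ga_t$ and with $\zeta=\dot\ga_t$. In view of~\eqref{action} and~\eqref{weyl}, we get periodic orbits~$O_i$ of~$X_t$ and weights $m_i\geq0$ with
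\[
\sum_im_i\int_{O_i}\ga_t=\sqrt{\ka\cH_t}+O(\ka^{(1-\de)/2})\,,\qquad\sum_im_i\int_{O_i}\dot\ga_t=T_k(t)+O(1)\,.
\]
The implicit constants are independent of~$k$. For large~$k$ the first sum is positive, so the collection of orbits is nonempty and its union is~$Z_\infty$. This proves item~(1).

It also shows that the supremum~$Q$ in item~(2) is positive, and we may assume that it is finite. Since $\int_O\dot\ga_t>0$ for every periodic orbit, the two identities imply
\[
\sqrt{\ka\cH_t}-C\ka^{(1-\de)/2}\leq Q\,(T_k(t)+C)\,.
\]
Dividing by $\sqrt\ka$ and letting $k\to\infty$, we obtain $\sqrt{\cH_t}\leq Q\,T(t)$. Together with~\eqref{good}, this is item~(2).\qed

\section{Almost existence and generic periodic orbits}\label{S.dyn}

\begin{proof}[Proof of Corollary~\ref{C.almost}]
In a monotone family, $\frac d{dt}\cH(X_t)=2\int_M\dot\ga_t(X_t)\,\mu>0$, so the helicity vanishes for at most one~$t$. Where it is positive, Theorem~\ref{T.2} applies. Where it is negative, replace $\mu$ by~$-\mu$, which reverses the orientation, and $\ga_t$ by~$\ga_{-t}$. The new family is monotone, has positive helicity, and consists of the fields $-X_{-t}$. So Theorem~\ref{T.2} applies again.

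For the second assertion, identify a neighborhood of the given component~$M$ with $I\times M$ so that $h=t$. The form $\Omega$ is exact there. After subtracting the differential of a function, its primitive has no $dt$~component, so $\Omega=dt\wedge\dot\ga_t+d\ga_t$ for a family of 1-forms~$\ga_t$ on~$M$. Nondegeneracy of~$\Omega$ means that $\dot\ga_t\wedge d\ga_t$ never vanishes. The family is thus monotone for $\mu:=\dot\ga_0\wedge d\ga_0$, and $X_t$ is parallel to the Hamiltonian field on $\{t\}\times M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C.generic}]
The nonvanishing exact fields form an open subset of a Fr\'echet space. Take a countable base $\{U_j\}$ of~$M$ that is closed under finite unions. Let $\mathcal O_j$ be the open set of fields having a nondegenerate periodic orbit that meets~$U_j$. The sets $\partial\mathcal O_j$ and $\{\cH=0\}$ are closed and nowhere dense, so the complement of their union is residual. Let $X$ belong to it. Reversing the orientation if necessary, we assume that $\cH(X)>0$, and it suffices to prove the inequality in the statement.

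Suppose that it fails for some primitive~$\ga$. Then some $U_j\subset M\setminus P$ satisfies
\[
\int_{M\setminus U_j}\max\{\ga(X),0\}\,\mu<\cH(X)\,.
\]
We can therefore choose a smooth function $\varphi>0$ with $\varphi>\ga(X)$ on $M\setminus U_j$ and $\int_M\varphi\,\mu<\cH(X)$. For small~$|t|$, the family $\ga_t:=\ga+t\varphi\la$ is monotone and satisfies
\[
\ga_t(X_t)<\dot\ga_t(X_t)\ \text{ on }M\setminus U_j\,,\qquad\int_M\ga_t\wedge d\ga_t>\int_M\dot\ga_t\wedge d\ga_t\,.
\]
By the second inequality and item~(2) of Theorem~\ref{T.2}, for almost every small~$t$ the field~$X_t$ has a periodic orbit~$O$ with $\int_O\ga_t>\int_O\dot\ga_t$. By the first inequality, $O$ meets~$U_j$.

It remains to make~$O$ nondegenerate. Take a small flow box with coordinates $(s,x,y)$ in which $i_{X_t}\mu=dx\wedge dy$ and $O$ is the axis $\{x=y=0\}$. Add to~$\ga_t$ the form $\ep\chi\,(x^2+y^2)\,ds$, where $\chi\geq0$ is a bump function centered on the axis. This preserves~$O$ and composes its linearized return map~$L$ with a rotation $R_\vartheta$ by a small nonzero angle. The analytic function $\vartheta\mapsto\operatorname{tr}(LR_\vartheta)$ has mean zero, so it is not identically~$2$. Hence $O$ is nondegenerate for small $\ep\neq0$.

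Thus $X\in\overline{\mathcal O_j}$. As $X\notin\partial\mathcal O_j$, we get $X\in\mathcal O_j$, which contradicts $U_j\cap P=\emptyset$.
\end{proof}

\end{document}
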